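# Hidden frequencies separate arithmetic progressions from corners

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a set $R\subset\mathbb N$ such that Szemerédi's theorem, for every length, holds with common difference in $R$, while some finite colouring of $\mathbb Z^2$ has no monochromatic corner with side in $R$. Thus recurrence of all orders for powers of one transformation does not imply recurrence for two commuting transformations. This answers questions of Bergelson, of Frantzikinakis, and of Host, Kra and Maass.

## 1. Introduction

Call $R\subset\mathbb N$ a *set of multiple recurrence* if for every $k$, every invertible measure-preserving system $(X,\mu,T)$ and every $A$ with $\mu(A)>0$, some $n\in R$ satisfies
$$\mu(A\cap T^{-n}A\cap\dots\cap T^{-kn}A)>0.$$
Equivalently, every set of integers of positive upper Banach density contains arbitrarily long progressions with difference in $R$. Such a set is good for recurrence of any finite family of integer powers of $T$.

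Bergelson [Be96] and Frantzikinakis [F16] asked whether a set can be good for double recurrence of powers of one transformation, but not for two commuting transformations. Host, Kra and Maass [HKM, §2.3] asked whether there is a set of topological multiple recurrence that is not a set of *simultaneous recurrence*, meaning recurrence for commuting homeomorphisms.

**Previous results.** Frantzikinakis, Lesigne and Wierdl [FLW], extending an example of Furstenberg, separated $k$-recurrence from $(k+1)$-recurrence. Alweiss [Al] found a set of nil-Bohr recurrence of all orders that is not a set of topological double recurrence. Alweiss and Farhangi [AF] found a set of differences for which van der Waerden's theorem holds with two colours but not three. In all these examples the obstruction already applies to progressions.

In the other direction, Frantzikinakis [F15] showed that correlation sequences of commuting transformations agree with those of one transformation up to errors small in uniform density. Leng [Len] showed that they are generalized nilsequences plus null sequences. To my knowledge the questions above were open, even if one requires only three-term progressions.

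**Theorem A.** *There are a set of multiple recurrence $R\subset\mathbb N$ and a colouring of $\mathbb Z^2$ with 72 colours such that no corner $\{(x,y),(x+n,y),(x,y+n)\}$ with $n\in R$ is monochromatic.*

Minimal systems carry invariant measures of full support, so $R$ is also a set of topological multiple recurrence. A minimal subsystem of the orbit closure of the colouring, with any invariant measure, shows that $R$ fails both topological and measurable recurrence for two commuting transformations. So both questions have the answer yes.

The construction also shows that the approximation in [F15] fails completely in the uniform norm.

**Theorem B.** *There are commuting measure-preserving transformations $T,S$ and functions $f,g$ of modulus one such that $\rho(n)=\int f\cdot T^ng\cdot S^ng\,d\mu$ satisfies*
$$\sup_{n\in\mathbb N}|\rho(n)-\rho'(n)|\ge1$$
*for every finite linear combination $\rho'$ of single-transformation correlations $\int\prod_{i=0}^kU^{in}f_i\,d\nu$, with $k$ arbitrary and $f_i$ bounded.*

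**The idea.** Glasscock, Koutsogiannis and Richter [GKR, Theorem B] construct a cocycle whose sums, along special times $m$, are close to $m\beta$ at every base point. The *hidden frequency* $\beta$ obstructs recurrence although the Kronecker factor does not see it.

We use this mechanism for a cocycle over a $\mathbb Z^2$-action. Along special times, indexed by parameters $(r,c)$, its horizontal and vertical sums add up to nearly $c\beta$ at every point outside a set that can be handled by colouring. The main work is to show that $\beta$ is hidden from all progression correlations. As in Kříž's example [Kr], $R$ is then assembled from finite pieces at separated scales.

## 2. The special times

Write $\mathbb T=\mathbb R/\mathbb Z$, $e(x)=e^{2\pi ix}$, and $\|x\|$ for the distance to $\mathbb Z$. For $D\ge2$ put
$$O=\mathbb Q[\delta]/(\delta^{D+1}),\qquad V=\delta O\times\delta^2O,\qquad \psi(h)=\log\cosh h\in\mathbb Q[[h]].$$
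For $\mathbf n=(r_1,\dots,r_D,c)\in\mathbb Z^{D+1}$ write $r=\sum r_j\delta^j$ and
$$s(\mathbf n)=s(r,c)=(r,\ \psi(r)+c\delta^D)\in V.$$
Choose $M\in\mathbb N$ so that the polynomial map $Ms$ has integer coefficients. Let $\Gamma\cong\mathbb Z^{2D-1}$ consist of the vectors of $V$ with coordinates in $M^{-1}\mathbb Z$.

**Theorem C.** *For every $k$ there is $D$ such that, for every measure-preserving $\Gamma$-action, all bounded $f_0,\dots,f_k$ and every irrational $\beta$,*
$$\mathcal A(f_0,\dots,f_k):=\mathbb E_{\mathbf n}\ e(\beta c)\int\prod_{i=0}^kT^{is(\mathbf n)}f_i\,d\mu=0 .$$

Here $\mathbb E$ is the limit of averages along any Følner sequence. We use the following known results.

**(F1) Convergence** [W, ZK]. Multiple correlations of commuting transformations, with polynomial iterates in several variables, have an average independent of the Følner sequence. Consequently such averages can be computed as iterated averages in any order. The weight $e(\beta c)$ is itself a correlation, so it is allowed.

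**(F2) Polynomial Szemerédi theorem** [BL]. For a $\mathbb Z^b$-action, a set $A$ of positive measure and a polynomial $p:\mathbb Z\to\mathbb Z^b$ with $p(0)=0$, some $m\ge1$ has $\mu(\bigcap_{i=0}^kT^{-ip(m)}A)>0$.

**(F3) Host–Kra factors** [HK, TZ]. For $W\le\Gamma$, let $\mathcal Z(W)$ be the join of the Host–Kra factors of all orders for the $W$-action. Let $P_W$ be the conditional expectation onto it.

- (a) $L^2(\mathcal Z(W))$ is the closed span of the dual functions $\mathbb E_{w\in W^l}\prod_{\omega\in\{0,1\}^l\setminus\{0\}}T^{\omega\cdot w}f_\omega$. Here $l\ge1$, the $f_\omega$ are bounded, and the limit is in $L^2$.
- (b) If $W'\le W$ then $\mathcal Z(W)\subset\mathcal Z(W')$, with equality when the index is finite (see [FK]).
- (c) If $f$ is $\mathcal Z(W)$-measurable, then $P_{W'}f$ is $\mathcal Z(W+W')$-measurable. This is the concatenation theorem of [TZ], together with the fact that projection onto a Host–Kra factor preserves measurability with respect to an invariant factor.
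- (d) If $P_{\mathbb Zv}f=0$, then $\mathbb E_m\int f\prod_jT^{a_jmv}g_j\,d\mu=0$ for bounded functions and distinct nonzero integers $a_j$.
- (e) For an ergodic action, $\mathcal Z(\Gamma)$ is an inverse limit of ergodic nilsystems [Gr].

**(F4) Equidistribution** [Lei]. Let $H$ be a connected, simply connected nilpotent Lie group, $\Lambda$ a lattice, and $g:\mathbb Z^b\to H$ polynomial.

- (a) For some $q$, along each coset of $q\mathbb Z^b$ the points $g(n)\Lambda$ lie in, and are well distributed in, a closed orbit of a closed connected subgroup.
- (b) They are well distributed in $H/\Lambda$ unless some nonzero continuous homomorphism $\eta:H\to\mathbb R$ with $\eta(\Lambda)\subset\mathbb Z$ makes all nonconstant coefficients of $\eta\circ g$ rational.

We also use a standard **compactness principle**. Suppose $S\subset\mathbb Z^b$ is such that, in every $\mathbb Z^b$-system, every $A$ of positive measure has $\mu(\bigcap_{i=0}^kT^{-iv}A)>0$ for some $v\in S$. Then for each $\alpha>0$ there are a finite $S'\subset S$ and $\varepsilon>0$ such that, whenever $\mu(A)\ge\alpha$, this measure exceeds $\varepsilon$ for some $v\in S'$. To see this, take a finite subcover of the compact set of invariant measures on $\{0,1\}^{\mathbb Z^b}$ that give the cylinder $\{x_0=1\}$ mass at least $\alpha$.

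## 3. Theorem C implies Theorems A and B

Fix an irrational $\beta$. Given $k$, take $D,s,\Gamma$ from Theorem C.

**Lemma 1.** *(i) There is a finite $E'_k\subset\mathbb N^{D+1}$, on which $\|\beta c\|>1/3$, with the following property. In every $\Gamma$-system, if $\mu(A)\ge1/k$, then $\mu(\bigcap_{i=0}^kT^{-is(\mathbf n)}A)>0$ for some $\mathbf n\in E'_k$.*

*(ii) There is a finitely supported probability measure $\sigma_k$ on $\mathbb N^{D+1}$ such that, for every $\Gamma$-system and all $|f_i|\le1$,*
$$\Big|\sum_{\mathbf n}\sigma_k(\mathbf n)e(-\beta c)\int\prod_{i=0}^kT^{is(\mathbf n)}f_i\,d\mu\Big|\le\frac1k.$$

*Proof.* (i) Let $\mu(A)>0$, and let $u(\mathbf n)$ be the measure of the intersection. Splitting $s$ into homogeneous parts gives $s(m\mathbf n)=\sum_{j=1}^Dm^js_j(\mathbf n)$. Apply (F2) and compactness to the $\mathbb Z^D$-action generated by the $T^{s_j(\mathbf n)}$. We get $m_0$ and $\varepsilon>0$ such that every $\mathbf n$ has $u(m\mathbf n)>\varepsilon$ for some $1\le m\le m_0$. Hence $\mathbb E\,u>0$.

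Theorem C, applied to the nonzero multiples of $\beta$, gives
$$\mathbb E\,w(\beta c)u(\mathbf n)=\int_{\mathbb T} w\cdot\mathbb E\,u\qquad(w\in C(\mathbb T)).$$
Take a nonzero $w\ge0$ supported in $\{\|x\|>1/3\}$ and average over $[1,N]^{D+1}$. We find $\mathbf n\in\mathbb N^{D+1}$ with $\|\beta c\|>1/3$ and $u(\mathbf n)>0$. Compactness gives $E'_k$.

(ii) Let $\mathbb D$ be the closed unit disc. The weighted averages over $[1,N]^{D+1}$ are uniformly bounded continuous functions on the compact space of invariant measures on $(\mathbb D^{k+1})^\Gamma$. By Theorem C they tend to zero pointwise, hence weakly. By Mazur's lemma some convex combination has supremum at most $1/k$. ∎

The next lemma produces the hidden frequency.

**Lemma 2.** *Let $E\subset\mathbb N^{D+1}$ be finite and $\varepsilon>0$. There are homomorphisms $a,b:\Gamma\to3\mathbb Z$, positive on $s(E)$, and a periodic $\varphi:\mathbb Z\to\mathbb T$ such that*
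$$\big\|\varphi(z+a(s(\mathbf n)))+\varphi(z+b(s(\mathbf n)))-2\varphi(z)-\beta c\big\|\le\varepsilon\qquad(z\in\mathbb Z,\ \mathbf n\in E).$$

*Proof.* For $\gamma=(u,v)\in\Gamma$ put $L_\pm\gamma=\pm u-v$, regarded as a polynomial in $\delta$ of degree at most $D$. In $O$ we have
$$e^{L_+s(\mathbf n)}+e^{L_-s(\mathbf n)}=2\cosh(r)\,e^{-\psi(r)-c\delta^D}=2-2c\delta^D.\tag{1}$$
Take a prime $p>\max(3M,D)$ with $c/p\le\varepsilon$ on $E$. Define
$$a(\gamma)=\frac{3M}{p}(L_+\gamma)(p),\qquad b(\gamma)=\frac{3M}{p}(L_-\gamma)(p).$$

The substitution $\delta\mapsto p$ is a ring homomorphism $\mathbb Z_{(p)}[\delta]/(\delta^{D+1})\to\mathbb Z/p^{D+1}$. The exponential series truncated at degree $D$ is a homomorphism from $p\mathbb Z/p^{D+1}$ to the units congruent to $1$ modulo $p$. Let $g$ be its value at $p/(3M)$. Then (1) gives, for all $z$,
$$g^z\big(g^{a(s(\mathbf n))}+g^{b(s(\mathbf n))}-2\big)\equiv-2cp^Dg^z\equiv-2cp^D\pmod{p^{D+1}}.$$
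Choose an integer $\xi$ with $|\beta+2\xi/p|\le1/p$, and put $\varphi(z)=\xi g^z/p^{D+1}$. This gives the inequality.

Finally, $\varphi$ has period $p^D$. So we may add to $a$ and $b$ a large multiple of $3Mp^Du_1$, where $u_1$ is the coefficient of $\delta$ in $u$. This makes them positive on $s(E)$. ∎

**Assembling the pieces.** Apply Lemma 2 to $E_k=E'_k\cup\operatorname{supp}\sigma_k$ with $\varepsilon=1/(12k)$. This gives $a_k,b_k$ and $\varphi_k$, of period $\ell_k$. Let $A_j$ be the largest value of $a_k$ or $b_k$ on $s(E_k)$ over $k\le j$. Define
$$m_1=2,\quad m_{j+1}=6jA_j\ell_1\cdots\ell_j\,m_j,\qquad t_1=0,\quad t_{j+1}=t_j+m_j/2,$$
$$\pi_k=m_{2k-1}a_k+m_{2k}b_k,\qquad R=\bigcup_k\pi_k(s(E'_k)).$$
Lemma 1(i), applied to the actions $\gamma\mapsto T^{\pi_k(\gamma)}$ for large $k$, shows that $R$ is a set of multiple recurrence.

Put $B_j=t_j+m_j\mathbb Z$. For $j'>j$ we have $B_{j'}\subset B_j+m_j/2$. So the sets $B_j$ are disjoint, and distinct points of $\bigcup_{j\ge J}B_j$ are at least $m_J/2$ apart. Let
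$$q_j(x)=1+\lfloor(x-t_j)/m_j\rfloor.$$
Then $q_j(x+n)-q_j(x)=|B_j\cap(x,x+n]|$ for $n>0$. Since $t_j\to\infty$ and $t_j\le m_j/2$, each $x$ has $q_j(x)=0$ for all large $j$. Thus the following sums are finite:
$$q(x)=\sum_jq_j(x),\qquad\Phi(x,y)=\sum_k\big[\varphi_k(q_{2k-1}(x)+q_{2k}(y))-\varphi_k(0)\big].$$

Let $\mathbf n\in E_k$, and write $n=\pi_k(s(\mathbf n))=am_{2k-1}+bm_{2k}$. The increment $q_j(x+n)-q_j(x)$ is as follows.

- For $j<2k-1$, it is divisible by $3\ell_1\cdots\ell_j$.
- For $j=2k-1$, it is congruent to $a$ modulo $3\ell_k$.
- For $j=2k$, it is $b+\epsilon$ with $\epsilon\in\{0,1\}$, because $am_{2k-1}\le m_{2k}/(6k)$.
- The increments for $j>2k$ are nonnegative with sum $\epsilon'\in\{0,1\}$, because $n\le m_{2k+1}/(6k)$.

Say that $x$ *has no carry* if $\epsilon=\epsilon'=0$. Since $3$ divides $a$ and $b$, this is equivalent to $q(x+n)\equiv q(x)\pmod3$. The integers with a carry have upper density at most $1/k$. If neither $x$ nor $y$ has a carry, only the $k$th summand of $\Phi$ changes, and Lemma 2 gives
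$$\|\Phi(x+n,y)+\Phi(x,y+n)-2\Phi(x,y)-\beta c\|\le\frac1{12k}.\tag{2}$$

*Proof of Theorem A.* Divide $\mathbb T$ into eight equal half-open arcs. Colour $(x,y)$ by $q(x)\bmod3$, by $q(y)\bmod3$, and by the arc containing $\Phi(x,y)$. In a monochromatic corner with side in $R$, neither $x$ nor $y$ has a carry, and
$$\|\Phi(x+n,y)+\Phi(x,y+n)-2\Phi(x,y)\|<1/4.$$
This contradicts (2), since $\|\beta c\|>1/3$. ∎

*Proof of Theorem B.* Regard $e(\Phi)$ as a point of $(S^1)^{\mathbb Z^2}$, with shifts $T,S$. Let $\mu$ be a weak limit of its empirical measures over $[1,N]^2$. Let $g$ be the coordinate at the origin, and let $f=\bar g^2$. By (2), $\rho(\pi_k(s(\mathbf n)))=e(\beta c)+O(1/k)$ on $E_k$. With Lemma 1(ii) this gives
$$\sum_{\mathbf n}\sigma_k(\mathbf n)e(-\beta c)\,(\rho-\rho')(\pi_k(s(\mathbf n)))\longrightarrow1\qquad(k\to\infty),$$
so $\sup|\rho-\rho'|\ge1$. ∎

It remains to prove Theorem C.

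## 4. The parameter $c$ is not a low-degree polynomial in $s$

**Proposition 3.** *For every $d$ and all sufficiently large $D$, no real polynomial $Q$ of degree at most $d$ satisfies $Q(s(r,c))=c$ identically.*

We turn such an identity into a linear relation between iterated integrals. Put $t=\tanh h$. For words $\sigma$ in $\{0,1\}$ define power series by $I_\varnothing=1$ and $I_{i\sigma}=\int_0^ht^iI_\sigma$. The following fact is classical (compare [Ch]).

**Lemma 4.** *The $I_\sigma$ are linearly independent over $\mathbb Q(t)$.*

*Proof.* Order words by length, then lexicographically. Take a nontrivial relation $\sum c_\sigma I_\sigma=0$ whose largest word is as small as possible and has coefficient $1$. That word has length $\ell\ge1$.

Differentiation in $h$ gives $\sum(c'_\sigma+c_{0\sigma}+tc_{1\sigma})I_\sigma=0$. Only smaller words occur, so all these coefficients vanish. Thus $c_\sigma$ is constant for $|\sigma|=\ell$, and for $|\sigma|=\ell-1$,
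$$\frac{dc_\sigma}{dt}=-\frac{c_{0\sigma}+tc_{1\sigma}}{1-t^2}.$$
The derivative of a rational function has no residues. Hence $c_{0\sigma}=c_{1\sigma}=0$, a contradiction. ∎

Let $\mathcal L$ be the $\mathbb Q$-span of the $I_\sigma$. It is a ring, by integration by parts. The nonempty words span its ideal $\mathcal L_+$ of series without constant term. Put $\Omega=\mathcal L+t\mathcal L$ and $\Omega_+=\mathcal L_++t\mathcal L_+$. Integration maps $\Omega$ into $\mathcal L_+$, and Lemma 4 gives
$$t+\lambda\notin\Omega_+\qquad(\lambda\in\mathbb Q).\tag{3}$$

**Local series.** A *local series* is a sequence $f=(f_m)_{m\ge1}$ of symmetric polynomials $f_m\in\mathbb Q[w_1,\dots,w_m]$ of uniformly bounded degree. Writing $|w|=\sum w_a$, it defines
$$f[r]=\sum_{m\ge1}\frac1{m!}\sum_{w\in\mathbb N^m}f_m(w)\,r_{w_1}\cdots r_{w_m}\delta^{|w|}.$$
Let $f[r]_u$ be the coefficient of $\delta^u$. Both $\mathrm{id}[r]=r$ and $\psi[r]=\psi(r)$ are local series, with constant $f_m$. Local series are closed under products. They are also closed under $\theta=\delta\,d/d\delta$, which multiplies $f_m$ by $|w|$. Define
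$$f^\flat(h,u)=\sum_{m\ge0}f_{m+1}(u,0,\dots,0)\frac{h^m}{m!}\in\mathbb Q[[h]][u],\qquad f^0=\int_0^hf^\flat(\cdot,0).$$
Then
$$(\theta f)^\flat=uf^\flat,\qquad(fg)^\flat=f^\flat g^0+f^0g^\flat,\qquad\mathrm{id}^\flat=1,\qquad\psi^\flat=t.$$
Let $\mathcal E=\{f:f^\flat\in\Omega[u]\}$ and $\mathcal E_+=\{f:f^\flat\in\Omega_+[u]\}$. These formulas show that $\mathrm{id},\psi\in\mathcal E$ and $\mathcal E\cdot\mathcal E\subset\mathcal E_+$. Also $\mathcal E$ is a *saturated* $\mathbb Q[\theta]$-module: if $p\ne0$ and $p(\theta)f\in\mathcal E$, then $f\in\mathcal E$.

For a finite $F\subset\mathcal E$ and $b\in\mathbb N$, an *identity of order $j$ with data $(F,b)$* is a polynomial identity
$$(\psi+\lambda\,\mathrm{id})[r]_D+P=0\qquad\text{for }r\in\delta^b\mathbb Q[\delta].\tag{4}$$
Here $\lambda\in\mathbb Q$, and $P$ is a rational linear combination of products $g_1[r]_{u_1}\cdots g_i[r]_{u_i}$ with $2\le i\le j$, $g_l\in F$ and $\sum u_l=D$.

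**Lemma 5.** *Given $j\ge2$ and $(F,b)$, there are a finite $F'\subset\mathcal E$ and $b'\in\mathbb N$, independent of $D$, with the following property. If $j>2$, each identity (4) implies one of order $j-1$ with data $(F',b')$. If $j=2$, then $F'\subset\mathcal E_+$, and (4) implies*
$$(\psi+\lambda\,\mathrm{id}+f)[r]_D=0\quad\text{for }r\in\delta^{b'}\mathbb Q[\delta],\quad\text{for some }f\in\operatorname{span}_{\mathbb Q}F'.\tag{5}$$

*Proof.* **Step 1: a basis.** A *probe* is a map
$$f\mapsto f_m(u-w_2-\dots-w_m,\ w_2,\dots,w_m)\in\mathbb Q[u],$$
where $m\ge1$ and the integers $w_2,\dots,w_m\ge b$ are fixed. Probes are $\mathbb Q[\theta]$-linear, with $\theta$ acting as $u$, and they separate local series.

The saturation of the module generated by $F$ is torsion-free of finite rank. So finitely many probes embed it in a finitely generated free module. It therefore has a finite basis $f^{(1)},\dots,f^{(A)}$, which lies in $\mathcal E$.

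The vectors $(\chi(f^{(\alpha)}))_\alpha$, as $\chi$ ranges over probes, generate $\mathbb Q[u]^A$. Otherwise there would be an irreducible $p$ and polynomials $c_\alpha$, not all divisible by $p$, such that $p$ divides every probe of $f=\sum c_\alpha(\theta)f^{(\alpha)}$. Then $p(|w|)$ divides every $f_m$. By saturation, $p$ divides every $c_\alpha$, a contradiction. Fix finitely many probes whose vectors generate.

Since $(\theta f)[r]_u=uf[r]_u$, we may rewrite $P$ in this basis. Its $j$-fold products take the form
$$\sum_{\alpha\in\{1,\dots,A\}^j}\ \sum_{|u|=D}K_\alpha(u)\prod_{l=1}^jf^{(\alpha_l)}[r]_{u_l},$$
where we take $K$ symmetric under simultaneous permutations of $\alpha$ and $u$.

**Step 2: a difference equation for $K$.** Identify a function of exponent vectors of sum $D$ with a linear functional on homogeneous polynomials of degree $D$, through its values on monomials. Say that it *kills* a homogeneous ideal if it vanishes on the degree-$D$ part. Put $\Delta=\prod_{l<l'}(y_l-y_{l'})$. We claim that for some $b'\ge b$ and $L$, both independent of $D$,
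$$\text{every }K_\alpha\text{ kills the ideal }\big((y_1\cdots y_j)^{b'}\Delta^L\big).\tag{6}$$

Take probes $\chi_1,\dots,\chi_j$ from our finite list, with $m_1,\dots,m_j$ variables, and let $m=\sum m_l$. Apply $\partial_{r_{w_1}}\cdots\partial_{r_{w_m}}$ to (4) at $r=0$. By the product rule,
$$\sum_\pi\Psi_\pi(w)=0\qquad(w_a\ge b,\ |w|=D),$$
where $\pi$ runs over the partitions of $\{1,\dots,m\}$ into at most $j$ blocks. Each $\Psi_\pi$ is a sum of terms of the form
$$(\text{a function of the block sums of }w)\times(\text{a polynomial in }w\text{ of degree}<N),$$
with $N$ independent of $D$.

Let $J_\pi\subset\mathbb Q[x_1,\dots,x_m]$ be generated by the $x_a-x_{a'}$ with $a,a'$ in the same block. Multiplication by such a generator corresponds to taking a difference that preserves block sums. So $\Psi_\pi$ kills $J_\pi^N$.

Now fix $\pi$ with consecutive blocks of sizes $m_1,\dots,m_j$, and let $y_l$ be the first variable of block $l$. Let $\Theta$ be the product of $(x_a-x_{a'})^N$ over pairs $a<a'$ in different blocks of $\pi$. Any other partition $\pi'$ with at most $j$ blocks joins such a pair, so $\Theta\in J_{\pi'}^N$. It follows that $\Psi_\pi$ kills
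$$(x_1\cdots x_m)^b\big((\Theta)+J_\pi^N\big).$$
Modulo $J_\pi$, the polynomial $\Theta$ divides a power of $\Delta$. So $(\Theta)+J_\pi^N$ contains a power of $\Delta$ independent of $D$.

Give the variables other than the $y_l$ the exponents prescribed by the probes. We conclude that
$$\sum_\alpha K_\alpha(u)\prod_l\chi_l(f^{(\alpha_l)})(u_l)$$
kills an ideal of the form in (6). Multiplying a function by $u_l$ corresponds to composing the functional with $y_l\partial_{y_l}$, which preserves this property if $L$ is increased by one. By Step 1, each $K_\alpha$ is a combination of the displayed functions with fixed polynomial coefficients. This proves (6).

**Step 3: merging two factors.** Restrict to $r\in\delta^{b'}\mathbb Q[\delta]$, so that only indices $u_l\ge b'$ matter. We have
$$(\Delta^L)=\bigcap_{l<l'}\big((y_l-y_{l'})^L\big),$$
and in finite dimension the annihilator of an intersection is the sum of the annihilators. So on this range $K_\alpha$ is a sum of functions indexed by pairs $l<l'$. The function for $(l,l')$ is a polynomial of degree less than $L$ in $u_l$ when $u_l+u_{l'}$ and the other indices are fixed. Finally,
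$$\sum_{u_l+u_{l'}=u}u_l^{\,i}\,f[r]_{u_l}\,g[r]_{u_{l'}}=\big((\theta^if)g\big)[r]_u.$$
This rewrites the $j$-fold products with $j-1$ factors. The new factors come from the finitely many series $(\theta^if^{(\alpha)})f^{(\alpha')}\in\mathcal E_+$ with $i<L$. Take these as $F'$, together with the basis if $j>2$. ∎

*Proof of Proposition 3.* We may assume $d\ge2$. If $Q$ exists, linear algebra gives one with rational coefficients. Give coefficients of $\delta^u$ weight $u$, and give $c$ weight $D$. We may replace $Q$ by its part of weight $D$. Comparing coefficients of $c$, and then setting $c=0$, gives an identity of order $d$ with data $(\{\mathrm{id},\psi\},1)$.

Repeated use of Lemma 5 gives (5), with $F'\subset\mathcal E_+$ and $b'$ depending only on $d$. Put $g=\psi+\lambda\,\mathrm{id}+f$. The polynomial $g_m$ has degree bounded in terms of $d$, and vanishes at all integer points with $w_a\ge b'$ and $|w|=D$. For any fixed $m_0$ and all large $D$, it therefore vanishes on the whole hyperplane $|w|=D$, for each $m\le m_0$. Hence $h^{m_0}$ divides $g^\flat(h,D)$.

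But $g^\flat(h,D)\in t+\lambda+\Omega_+$ is nonzero by (3). It lies in a finite-dimensional space of power series depending only on $d$. Nonzero elements of that space have bounded order of vanishing. Taking $m_0$ above this bound gives a contradiction. ∎

## 5. Reduction to nilsystems

We use Bergelson's PET induction [Be87]. Replacing functions by dual functions to gain control in new directions is an idea from the seminorm smoothing of Frantzikinakis and Kuca [FK].

**Lemma 6.** *Let $W\le\Gamma$ and*
$$p(m)=v_0+mv_1+m^2v+q(m),$$
*where $v_0,v_1,v\in\Gamma$, $v\neq0$, and $q$ is a polynomial with coefficients in $W$. Let $f_0,\dots,f_k$ be bounded. Suppose $P_{\mathbb Zv}f_{i_0}=0$, and $f_i$ is $\mathcal Z(W)$-measurable for $i\ne i_0$. Then*
$$\mathbb E_m\int\prod_iT^{ip(m)}f_i\,d\mu=0.$$

*Proof.* By invariance, shift the indices so that $i_0=0$. Negative indices are now allowed. By (F3a), approximating one function at a time, we may assume that each $f_i$ with $i\ne0$ is a dual function, with averaging variable $w^{(i)}\in W^{l_i}$.

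Let $\Sigma=\prod_{i\ne0}W^{l_i}$. On bounded maps $F:\Sigma\to L^\infty(\mu)$, let $\tau(F)$ be an ultrafilter limit of box averages of $\int F(w)\,d\mu$. This positive functional is invariant under the action
$$(T^{(\gamma,w')}F)(w)=T^\gamma F(w+w')$$
of $\Gamma\times\Sigma$. Regard $f_0$ as a constant map, and put $F_{i,\omega}(w)=T^{\omega\cdot w^{(i)}}f_{i,\omega}$. Our integral equals
$$\tau\Big(f_0\prod_{i,\omega}T^{ip(m)}F_{i,\omega}\Big).$$
Since $\omega\ne0$, the effect of $T^{iq(m)}$ on $F_{i,\omega}$ is that of translating one coordinate of $w^{(i)}$ by $iq(m)$. So we can move $q$ into the $\Sigma$-component.

We obtain $\tau$ of a product of terms $T^{P(m)}F$, with polynomials $P:\mathbb Z\to\Gamma\times\Sigma$. Call the term $f_0$ *marked*. The following properties hold.

1. The $\Gamma$-component of each $P$ has the form $\gamma+m\ell+\kappa m^2v$ with $\kappa\in\mathbb Z$.
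2. Marked terms have function $f_0$ or $\bar f_0$. They share one value of $\kappa$, which no unmarked term has. Their vectors $\ell$ are distinct and congruent modulo $\mathbb Zv$.
3. All unmarked polynomials are nonconstant.

Suppose the Cesàro averages do not tend to zero. If there are unmarked terms, subtract an unmarked polynomial of least degree from all the polynomials. This leaves $\tau$ unchanged, and marked terms now have $\kappa\ne0$.

Let $u_m$ be the product of the terms whose polynomials are now nonconstant. By Cauchy–Schwarz and van der Corput's lemma, for infinitely many $h$ the averages of $\tau(u_{m+h}\bar u_m)$ do not tend to zero. Mark both copies of each marked term. The shift changes their $\ell$ by $2h\kappa v$, so properties 1–3 hold again for all but finitely many $h$.

For each degree, count the distinct leading coefficients of the unmarked polynomials of that degree. Our operation lowers the count at the degree of the subtracted polynomial, and preserves the counts at higher degrees. So the process terminates with no unmarked terms.

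Since $\Sigma$ fixes $f_0$, subtracting one marked polynomial now leaves an average of the form in (F3d). That average is zero, a contradiction. ∎

Call $W$ *sufficient* if for all bounded $f_i$ there are bounded $\mathcal Z(W)$-measurable $f'_i$ with $\mathcal A(f_0,\dots,f_k)=\mathcal A(f'_0,\dots,f'_k)$. The trivial group is sufficient, since $\mathcal Z(0)$ is the whole $\sigma$-algebra.

**Proposition 7.** *$\Gamma$ is sufficient.*

*Proof.* Suppose $W$ is sufficient. Suppose also that $\zeta:\mathbb Z\to\mathbb Z^D$ is a polynomial such that, for each $(r,c)$, the polynomial $m\mapsto s(r+\zeta(m),c)$ has the form in Lemma 6, with one fixed $v$. We claim that $W+\mathbb Zv$ is sufficient.

By (F1), we can compute $\mathcal A$ by replacing $r$ with $r+\zeta(m)$ and averaging over $m$ first. Start with $\mathcal Z(W)$-measurable functions. Lemma 6 lets us replace each $f_i$ in turn by $P_{\mathbb Zv}f_i$. By (F3b) and (F3c), the new function is measurable for $\mathcal Z(W+\mathbb Zv)\subset\mathcal Z(W)$. This proves the claim.

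Put $W_a=\Gamma\cap(0\times\delta^{2a}O)$ for $a\ge1$. This group is trivial when $2a>D$. Suppose $W_{a+1}$ is sufficient and $2a\le D$. Take $h=\delta^a$ or $h=\delta^a+\delta^{a+1}$. Since $\psi''(r)\equiv1\pmod{\delta^2}$ and $\psi'''(r)\equiv0\pmod\delta$, Taylor's formula gives
$$\psi(r+mh)\equiv\psi(r)+m\psi'(r)h+m^2h^2/2\pmod{\delta^{2a+2}}.$$
The claim, with $\zeta(m)=mh$, lets us adjoin $(0,\delta^{2a}/2)$ and $(0,\delta^{2a}/2+\delta^{2a+1})$. The resulting group has finite index in $W_a$, so $W_a$ is sufficient. By downward induction, $W_1$ is sufficient.

Finally, $\zeta(m)=m^2\delta^j$ lets us adjoin $(\delta^j,0)$ for each $j$. This gives a subgroup of finite index in $\Gamma$. ∎

By ergodic decomposition, Proposition 7, (F3e) and $L^2$ approximation, it is enough to prove Theorem C for continuous functions on an ergodic nilsystem.

## 6. Nilsystems

We may assume $k\ge2$. Put $K=k(k+1)$ and $d=kK$, and choose $D$ by Proposition 3. We first treat nilmanifolds of step at most $d$. We then show that progression averages see nothing of higher step.

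### Bounded step

Let $\mathcal P_j$ be the space of real polynomials $Q(s(\mathbf n))$ with $\deg Q\le j$. It contains the constants and is spanned by rational polynomials. Also $\mathcal P_i\mathcal P_j\subset\mathcal P_{i+j}$, and $c\notin\mathcal P_d$ by Proposition 3.

**Lemma 8.** *Let $H,\Lambda$ be as in (F4), and let $\mathfrak h$ be the Lie algebra of $H$. Let $\mathfrak h=\mathfrak h_1\supset\dots\supset\mathfrak h_{d+1}=0$ be rational subspaces with $[\mathfrak h_i,\mathfrak h_j]\subset\mathfrak h_{i+j}$. Suppose $\log g\in\sum_{j=1}^d\mathfrak h_j\otimes\mathcal P_j$. Then*
$$\mathbb E_{\mathbf n\in C}\ e(\beta c)F(g(\mathbf n)\Lambda)=0$$
*for every continuous $F$ and every coset $C$ of a finite-index subgroup of $\mathbb Z^{D+1}$.*

*Proof.* We induct on $\dim H$, the zero-dimensional case being clear. By the Baker–Campbell–Hausdorff formula, such maps $g$ form a group containing the constants. Translating $F$, we may assume $g(0)=1$.

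If $(g(\mathbf n)\Lambda,\beta c)$ is well distributed in $H/\Lambda\times\mathbb T$ along $C$, we are done. Otherwise (F4b) gives $(\eta,m)\ne0$, with $m\in\mathbb Z$, such that $\eta\circ g+m\beta c$ is a rational polynomial. Apply a rational linear functional that kills $\mathcal P_d$ and sends $c$ to $1$. We get $m\beta\in\mathbb Q$, so $m=0$. Hence $\eta\ne0$, and $p=\eta\circ g$ is rational.

Identify $\eta$ with its differential. Let $j$ be largest with $\eta(\mathfrak h_j)\neq0$, so that $p\in\mathcal P_j$. Choose a rational $Z\in\mathfrak h_j$ with $\eta(Z)=1$, and write $g=g'\exp(pZ)$. Then $g'$ takes values in $H'=\ker\eta$. Expanding in a basis adapted to $\mathcal P_1\subset\dots\subset\mathcal P_d$ shows that
$$\log g'\in\sum_i(\mathfrak h_i\cap\ker\eta)\otimes\mathcal P_i.$$

The sequence $\exp(p(\mathbf n)Z)\Lambda$ is periodic. Split $C$ into cosets on each of which it equals $h_0\Lambda$ for a fixed rational element $h_0$. On each, apply the induction hypothesis to $g'$, the lattice $H'\cap h_0\Lambda h_0^{-1}$, and the function $h\mapsto F(hh_0\Lambda)$. ∎

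### Arbitrary step

Let $X$ be an ergodic $\Gamma$-nilsystem. Let $G$ be the universal cover of the identity component of its Lie group, with Lie algebra $\mathfrak g$. The group $\Gamma$ acts on $\mathfrak g$ by commuting unipotent automorphisms $U^v=\exp N(v)$. The map $N$ extends linearly to $V_{\mathbb R}=V\otimes\mathbb R$, and its values are commuting nilpotent derivations.

By ergodicity, $G\rtimes\Gamma$ acts transitively on $X$, with a discrete stabilizer $\Lambda$. Put $H=G\rtimes V_{\mathbb R}$. For $m\ge2$, the $m$th term $\mathfrak h_m$ of the lower central series of its Lie algebra is spanned by brackets of $j\ge1$ elements
$$N(v_{l,1})\cdots N(v_{l,a_l})Y_l\quad(Y_l\in\mathfrak g),\qquad\text{with }\sum_{l=1}^j(a_l+1)\ge m.\tag{7}$$
In particular $H$ is nilpotent. The group $\Lambda$ is a lattice in $H$, and $X$ is a closed subset of $H/\Lambda$ whose components are $G$-orbits.

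Fix a component $X_0$ and a point $x_0\in X_0$. Choose $g\in G$ acting totally ergodically on the connected nilmanifold $X_0$. Apply (F4a) to
$$(m,\mathbf n)\mapsto\big((T^{is(\mathbf n)}g^mx_0)_{i=0}^k,\ \beta c\big),$$
and average over $m\in q\mathbb Z$ first. For each coset $C$ of $q\mathbb Z^{D+1}$, we obtain a closed orbit of a connected group $L\le G^{k+1}\times\mathbb R$ with two properties.

- It contains the images of $X_0$ under the maps $x\mapsto((T^{is(\mathbf n)}x)_i,\beta c)$, for all $\mathbf n\in C$.
- Its Haar measure $\nu$ is the average over $C$ of the images of the Haar measure of $X_0$.

The orbit lies in $X_0\times\dots\times X_k\times\mathbb T$ for certain components $X_i$. Let $\mathfrak l$ be the Lie algebra of $L$. Differentiating the maps above in $x$ gives
$$\big(Y,\,U^{s(\mathbf n)}Y,\dots,U^{ks(\mathbf n)}Y,\ 0\big)\in\mathfrak l\qquad(Y\in\mathfrak g,\ \mathbf n\in C).\tag{8}$$
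Let $\mathfrak n_i$ be the set of $Y\in\mathfrak g$ such that the vector with $Y$ in position $i$ and zeros elsewhere lies in $\mathfrak l$. By (8), $\mathfrak l$ projects onto each factor $\mathfrak g$. So $\mathfrak n_i$ is an ideal of $\mathfrak g$.

**Lemma 9.** *$\mathfrak h_{d+1}\subset\mathfrak n_i$ for every $i$.*

*Proof.* **Step 1: products of $K$ derivations.** Take $\mathbf n_0,\dots,\mathbf n_k\in C$ and put $U_a=U^{s(\mathbf n_a)}$. Combine the vectors (8) using the adjugate of the Vandermonde matrix $(U_a^{\,i})$, whose entries commute. This gives
$$\prod_{a<b}(U_b-U_a)\,\mathfrak g\subset\mathfrak n_i.$$
Each $U_b-U_a$ is $N(s(\mathbf n_b)-s(\mathbf n_a))$ times an invertible operator commuting with all $N(v)$. Therefore
$$\prod_{a<b}N\big(s(\mathbf n_b)-s(\mathbf n_a)\big)\,\mathfrak g\subset\mathfrak n_i.$$

This is a polynomial condition on the $\mathbf n_a$, so it holds for all real parameters. Put $\mathbf n_a=\mathbf n+a\varepsilon\mathbf n'$ and take the coefficient of $\varepsilon^{K/2}$. We obtain $N(v)^{K/2}\mathfrak g\subset\mathfrak n_i$ for every tangent vector $v=ds_{\mathbf n}(\mathbf n')$.

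The tangent vectors at $r=0$ include all $(h,0)$, and those at $r=\delta$ include all $(h,h\tanh\delta)$, for $h\in\delta O\otimes\mathbb R$. So every $v\in V_{\mathbb R}$ is a sum of two tangent vectors. The binomial theorem gives $N(v)^K\mathfrak g\subset\mathfrak n_i$, and polarization gives
$$N(v_1)\cdots N(v_K)\,\mathfrak g\subset\mathfrak n_i\qquad(v_1,\dots,v_K\in V_{\mathbb R}).$$

**Step 2: brackets of $k$ elements.** We first show that for $i\neq j$ the $(i,j)$ marginal of $\nu$ is the product measure on $X_i\times X_j$. For continuous $f,f'$ supported on $X_i,X_j$ respectively, the integral of $f\otimes f'$ is
$$\mu(X_0)^{-1}\,\mathbb E_{\mathbf n\in C}\int f\cdot T^{(j-i)s(\mathbf n)}f'\,d\mu.$$
The nonconstant coefficients of $s$ span $V$, since its tangent vectors do. By Weyl's theorem and the spectral theorem, only eigenfunctions with eigenvalues of finite order contribute to this average. On an ergodic nilsystem these are continuous with finitely many values, hence constant on components. So the average vanishes when $\int f'=0$, as required.

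It follows that $\mathfrak l$ projects onto $\mathfrak g\times\mathfrak g$ in every pair of positions. We now use a standard commutator argument for subdirect products (compare [BM]). Fix $i$. For each of the $k$ indices $j\ne i$, choose an element of $\mathfrak l$ with an arbitrary entry $Y_j$ in position $i$ and zero in position $j$. An iterated bracket of these elements vanishes outside position $i$. Hence $\mathfrak n_i$ contains all brackets of $k$ elements of $\mathfrak g$.

**Step 3.** Consider a bracket (7) with $m=d+1=kK+1$. If $j\ge k$, it lies in $\mathfrak n_i$ by Step 2. Otherwise some $a_l\ge K$, and it lies in the ideal $\mathfrak n_i$ by Step 1. ∎

*Proof of Theorem C.* Let $H_{d+1}=\exp\mathfrak h_{d+1}\le G$. By Lemma 9, each measure $\nu$ is invariant under $H_{d+1}$ acting on any single coordinate. So $\mathcal A(f_0,\dots,f_k)$ is unchanged when each continuous $f_i$ is replaced by its average over the compact $H_{d+1}$-orbits.

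The averaged functions descend to the image of $X$ in the nilmanifold $H/H_{d+1}\Lambda$, which has step at most $d$. Extend them continuously to that nilmanifold. For fixed $x=h\Lambda\in X$, the map
$$\mathbf n\mapsto\big(\exp(is(\mathbf n))\,h\big)_{i=0}^k\in(H/H_{d+1})^{k+1}$$
satisfies the hypothesis of Lemma 8 for the lower central series. Hence, for the averaged functions,
$$\mathbb E_{\mathbf n}\ e(\beta c)\prod_{i=0}^kf_i(T^{is(\mathbf n)}x)=0\qquad\text{for every }x\in X.$$
Integrating over $x$, with dominated convergence, gives $\mathcal A(f_0,\dots,f_k)=0$. ∎

This completes the proofs of Theorems A and B.
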